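\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\1}[1]{{\mathbf 1}{\{#1\}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\ES}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\ex}{\mathrm{ex}}

\title[Local trapping and the Sinai bound]{Local trapping and the Sinai bound for elliptic random walks in random environments in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random walk in random environments, Trapping, Heat kernel, Ellipticity}
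\subjclass[2020]{primary 60K37; secondary 82D30}

\begin{document}

\begin{abstract}
We study trapping for random walks in i.i.d.~random environments on $\Z^d$, with no assumption of transience, symmetry or small disorder. Our main result is that no uniformly elliptic walk is slower than Sinai's walk: the annealed probability of being at any given site at time $n$ is at most $C(\log n)^{-2d}$, and the probability of staying in a box of radius $L$ up to time $n$ is at most $C\exp(-c(\log n)^2/L)$. Both bounds are optimal for $d=1$. For $d\geq 2$ and an arbitrary elliptic law, we show that the exponent $2d$ can only be lowered by traps contained in one fixed box, and that these traps then determine the exponent exactly.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask how slow a random walk in an i.i.d.~random environment (RWRE) on $\Z^d$ can be. For $d=1$ the environment builds traps of all sizes, and Sinai's walk travels only a distance of order $(\log n)^2$ in $n$ steps. For $d\geq 2$ it is believed that large traps play no role, so that only traps of bounded size can slow the walk down.

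Fribergh and Kious~\cite{FK} studied this principle for walks that satisfy a strong form of directional transience. That hypothesis is what rules out the large traps. To our knowledge, no quantitative bound on large traps was available for a general law, apart from the obvious one: a uniformly elliptic walk leaves a box of radius $L$ within time $e^{CL}$.

Here we replace $e^{CL}$ by $e^{C\sqrt L}$ for every uniformly elliptic law in every dimension. We prove a heat kernel bound (see Theorem~\ref{thm_heat}) and a Gaussian tail for the depth of traps (see Theorem~\ref{thm_exit}). We then remove uniform ellipticity, without assuming any moment, and show that anything slower is caused by local traps (see Theorem~\ref{thm_local}).

\subsection{Definition of the model}

Let $d\geq 1$, let $U=\{\pm e_1,\ldots,\pm e_d\}$, and let $\mathcal P$ be the set of probability vectors indexed by $U$. An environment is a family $\omega=(p^\omega(x,\cdot))_{x\in\Z^d}\in\mathcal P^{\Z^d}$. Throughout, the vectors $p^\omega(x,\cdot)$ are i.i.d.~under a law $\bP$, with expectation $\bE$.

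Under the \emph{quenched law} $P^\omega_x$, the walk $(X_n)_{n\geq0}$ is the Markov chain started at $x$ which jumps from $y$ to $y+e$ with probability $p^\omega(y,e)$. The \emph{annealed law} is $\PR_x=\int P_x^\omega\,d\bP$, and $\PR=\PR_0$. The corresponding expectations are $E^\omega_x$, $\ES_x$ and $\ES$.

We always assume ellipticity:
\begin{equation}\tag{$E$}
p^\omega(0,e)>0\quad\text{for all }e\in U,\qquad \bP\text{-a.s.}
\end{equation}
The environment is uniformly elliptic if, for some $\kappa>0$,
\begin{equation}\tag{$UE$}
p^\omega(0,e)\geq\kappa\quad\text{for all }e\in U,\qquad \bP\text{-a.s.}
\end{equation}

\subsection{Former results and open questions}

On $\Z$, the walk is reversible and moves in a potential which is a sum of i.i.d.~variables. When these are centered and non-degenerate, the valleys of width $L$ have depth of order $\sqrt L$, and $X_n/(\log n)^2$ converges in law~\cite{Sin}. The almost sure envelopes were found in~\cite{HS}, and the same scaling occurs on strips~\cite{BG}.

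For $d\geq 2$ there is no potential, and large traps have been controlled only under additional hypotheses. These are of three kinds.
\begin{enumerate}
\item \emph{Directional transience.} Under $(UE)$, quantitative forms of it imply ballisticity~\cite{Szn,BDR}, and the recent preprint~\cite{OAI} obtains ballisticity from directional transience alone. Under $(E)$ and a quantitative transience condition, criteria that exclude local traps are given in~\cite{CR,BRS,FK,RR}.
\item \emph{Small disorder.} For $d\geq 3$, small isotropic perturbations of the simple random walk are diffusive~\cite{BK}. See~\cite{BZ,BB} for their exit laws.
\item \emph{A special structure.} Examples are balanced environments~\cite{Law,BD}, environments that are deterministic in several coordinates~\cite{BSZ}, and Dirichlet environments~\cite{Sab,ST}.
\end{enumerate}
Among the results valid for all uniformly elliptic laws are the large deviation principles of~\cite{Var}. They concern the scale $n$ and give no quantitative lower bound on the displacement. It is expected that every such walk spreads at least diffusively, in the following sense.

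\begin{conjecture}\label{conj}
If $d\geq 2$ and $(UE)$ holds, then $\sup_y\PR[X_n=y]\leq n^{-d/2+o(1)}$.
\end{conjecture}

This would imply transience for $d\geq 3$, a long-standing open problem. We do not prove Conjecture~\ref{conj}, nor any polynomial bound. We prove the bound that is common to all dimensions, namely that the one-dimensional mechanism is the worst possible one. The proof uses no potential, no regeneration structure and no perturbative expansion. It rests on one observation: \emph{two independent traps can always be translated until they touch, whereas in a single environment two traps rarely touch without merging.}

Several ingredients are borrowed. The loop weights that we use are those of the random walk loop measure (see~\cite{LL}). Sliding one lattice object against another is the joining procedure used by Madras~\cite{Mad} for polygons and trees. The second moment argument of Section~\ref{sect_pack} is akin to the density bounds obtained in~\cite{TS} from the positivity of the structure factor of a sphere packing. Finally, Lemma~\ref{lem_box} is a rigorous variant of the heuristic of~\cite[Section 4.3]{FK}, in which the corners of a trap are moved onto a smaller set.

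\subsection{Plan of the article}

Section~\ref{sect_not} contains notations and elementary facts about loops. The theorems are stated in Section~\ref{sect_res} and discussed in Section~\ref{sect_disc}, where the main idea is shown in its simplest form. Section~\ref{sect_proof} treats the uniformly elliptic case. Its two key steps, the contact estimates of Section~\ref{sect_contact} and the packing estimates of Section~\ref{sect_pack}, only need $(E)$. They are used again in Section~\ref{sect_local}, which deals with local traps.

The letters $c$ and $C$ denote positive finite constants, which can differ from one occurrence to the next. They depend only on $d$ and $\kappa$, except in the proof of Theorem~\ref{thm_local}, where they may depend on $\bP$ and on the exponents fixed there.

\section{Basic notations and loops}\label{sect_not}

We write $x\sim y$ when $x-y\in U$, and $B_L=\{x\in\Z^d:\|x\|_\infty\leq L\}$. For $A,A'\subset\Z^d$, we set
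\[
\partial A=\{y\notin A: y\sim x\text{ for some }x\in A\},\qquad A-A'=\{x-x':x\in A,\ x'\in A'\}.
\]
We use the stopping times
\[
T_A=\inf\{n\geq 0:X_n\in A\},\quad T_A^+=\inf\{n\geq 1:X_n\in A\},\quad T_A^{\ex}=T_{\Z^d\setminus A}.
\]
A function $F$ of a finite set is \emph{decreasing} if $F(A)\geq F(A')$ whenever $A\subset A'$.

\subsection{Loops}

A nearest-neighbor path $\gamma=(\gamma_0,\ldots,\gamma_n)$ has length $\abs\gamma=n$, range $\Ra(\gamma)=\{\gamma_0,\ldots,\gamma_n\}$ and weight
\[
p^\omega(\gamma)=\prod_{k<n}p^\omega(\gamma_k,\gamma_{k+1}-\gamma_k).
\]
Two paths are \emph{disjoint} if their ranges are. They \emph{touch} if they are disjoint and some site of one is a neighbor of some site of the other. By independence,
\begin{equation}\label{indep}
\bE[p^\omega(\gamma)p^\omega(\gamma')]=\bE[p^\omega(\gamma)]\,\bE[p^\omega(\gamma')]\qquad\text{if $\gamma$ and $\gamma'$ are disjoint.}
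\end{equation}

A \emph{loop rooted at $x$} is a path with $\gamma_0=\gamma_n=x$. Its visits to $x$ cut it into excursions, whose number is denoted by $i(\gamma)$. Permuting these excursions changes neither the length, nor the range, nor the weight of the loop.

For the walk, let $\sigma_0=0$ and let $\sigma_i$ be the time of the $i$-th return to the starting point. We define, for $i\geq1$,
\[
R_i=\{X_0,\ldots,X_{\sigma_i}\},\qquad W_i=\frac{i}{\sigma_i}.
\]
When $\sigma_i=\infty$, the variable $W_i$ and any expression multiplied by it are set to $0$. Thus $W_i\in[0,1]$ is the fraction of time spent at the root. We write $\ES^{\otimes 2}$ for the expectation over two walks started at $0$ in \emph{independent} environments, with primes marking the second walk.

\subsection{Geometric times}

For $\lambda\in(0,1]$, let $\zeta_\lambda$ be independent of everything else and equal to $n\geq0$ with probability $\lambda(1-\lambda)^n$. We set
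\[
w_\lambda(x)=P_x^\omega[X_{\zeta_\lambda}=x],\qquad f(S)=\bE[w_{e^{-S}}(0)]\quad (S\geq 0).
\]
By the strong Markov property and the lack of memory of $\zeta_\lambda$,
\begin{equation}\label{hit}
P^\omega_x[X_{\zeta_\lambda}=y]=P_x^\omega[T_y\leq\zeta_\lambda]\,w_\lambda(y).
\end{equation}

\begin{lemma}\label{lem_w}
The function $f$ is non-increasing, and $\ES[W_j]\leq 6f(\log j)$ for all $j\geq1$.
\end{lemma}

\begin{proof}
Summing over the number of returns gives
\[
w_\lambda(0)^{-1}=E_0^\omega\Bigl[\sum_{0\leq k<\sigma_1}(1-\lambda)^k\Bigr].
\]
This proves the first claim. It also shows that $w_{1/j}(0)\geq 1/m$, where $m=E_0^\omega[\sigma_1\wedge j]$.

Under $P_0^\omega$, the time $\sigma_j$ stochastically dominates a sum of $j$ independent copies of $\sigma_1\wedge j$. This sum has mean $jm$ and variance at most $j^2m$, so it is below $jm/2$ with probability at most $4/m$. Since $W_j\leq 1$, we get $E_0^\omega[W_j]\leq 6/m$.
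\end{proof}

\begin{lemma}\label{lem_shuffle}
Let $j\geq1$.
\begin{enumerate}
\item If $i\geq j$ and $F\geq 0$ is decreasing, then $\ES[W_iF(R_i)]\leq\ES[W_jF(R_j)]$.
\item For any $A\subset\Z^d$ and $\lambda\in(0,1]$,
\[
\PR[X_{\zeta_\lambda}=0,\ \zeta_\lambda<T_A^{\ex}]\leq\lambda j+4\,\ES[W_j;R_j\subset A].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i\geq j$. Condition on $\{\sigma_i<\infty\}$ and on the unordered collection of the first $i$ excursions. This determines $\sigma_i$ and $R_i$. The order of the excursions is uniform, so the conditional mean of $\sigma_j$ is $j\sigma_i/i$. By Jensen's inequality, the conditional mean of $W_j$ is at least $W_i$. Since $R_j\subset R_i$, part (1) follows.

The left-hand side of (2) equals $\lambda\sum_{i\geq0}\ES[(1-\lambda)^{\sigma_i};\sigma_i<T_A^{\ex}]$. The terms $i<j$ contribute at most $\lambda j$. For $i\geq j$, Markov's inequality shows that $\sigma_i\geq i/(2W_j)$ with conditional probability at least $1/2$. These terms therefore contribute at most
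\[
2\lambda\,\ES\Bigl[\sum_{i\geq1}e^{-\lambda i/(2W_j)};\ \sigma_j<T_A^{\ex}\Bigr]\leq 4\,\ES[W_j;R_j\subset A].\qedhere
\]
\end{proof}

\section{Results}\label{sect_res}

\subsection{A universal heat kernel bound}

Our main result requires nothing but uniform ellipticity.

\begin{theorem}\label{thm_heat}
Let us consider a RWRE on $\Z^d$, $d\geq 1$, in an i.i.d.~environment satisfying $(UE)$. There exists $C=C(d,\kappa)$ such that, for all $n\geq 2$,
\[
\sup_{y\in\Z^d}\PR[X_n=y]\leq\bE\Bigl[\sup_{x\in\Z^d}P_x^\omega[X_n=0]\Bigr]\leq\frac{C}{(\log n)^{2d}}.
\]
In particular, $\PR[X_n\in B_L]\leq C\bigl(L/(\log n)^2\bigr)^d$ for all $L\geq1$.
\end{theorem}

\subsection{The depth of large traps}

The next theorem says that the deepest trap in a box of radius $L$ has depth $O(\sqrt L)$, with a Gaussian tail.

\begin{theorem}\label{thm_exit}
Under the assumptions of Theorem~\ref{thm_heat}, there exist $c$ and $C$, depending only on $d$ and $\kappa$, such that for all $n\geq2$ and $L\geq 1$,
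\[
\bE\Bigl[\max_{x\in B_L}P_x^\omega[T^{\ex}_{B_L}>n]\Bigr]\leq C\exp\Bigl(-c\,\frac{(\log n)^2}{L}\Bigr).
\]
\end{theorem}

\begin{corollary}\label{cor_lil}
Under the same assumptions, $\bP$-a.s.~for all large $L$,
\[
\max_{x\in B_L}E_x^\omega[T^{\ex}_{B_L}]\leq\exp\bigl(C\sqrt{L\log\log L}\bigr).
\]
Furthermore,
\[
\liminf_{n\to\infty}\ \frac{\log\log\log n}{(\log n)^2}\,\max_{k\leq n}\|X_k\|_\infty\geq c,\qquad\PR\text{-a.s.}
\]
\end{corollary}

\subsection{A criterion for local trapping}

Without $(UE)$, a few sites can hold the walk for an arbitrarily long time, and Theorem~\ref{thm_heat} fails. We measure the slowdown by
\[
\bar p_n=\frac1n\sum_{k=0}^{n-1}\PR[X_k=0],\qquad
\alpha=\liminf_{n\to\infty}\frac{\log(1/\bar p_n)}{\log\log n}\in[0,\infty].
\]
By the quenched strong Markov property and translation invariance,
\begin{equation}\label{offdiag}
\frac1n\sum_{k=0}^{n-1}\PR_x[X_k=y]\leq\bar p_n\qquad\text{for all }x,y\in\Z^d.
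\end{equation}
We measure the strength of the traps inside a finite set $A$ by
\[
\beta(A)=\sup\Bigl\{s\geq0:\ \max_{x\in A}\ES_x\bigl[(\log T_A^{\ex})^s\bigr]<\infty\Bigr\}\in[0,\infty].
\]

\begin{theorem}\label{thm_local}
For each $d\geq 2$ there is a finite box $\BB$, depending only on $d$, such that every RWRE on $\Z^d$ in an elliptic i.i.d.~environment satisfies
\[
\min\{\beta(\BB),2d\}\leq\alpha\leq\beta(\BB).
\]
In particular, $\alpha<2d$ if, and only if, $\beta(\BB)<2d$, and in that case $\alpha=\beta(\BB)$.
\end{theorem}

\section{Discussion on the main results}\label{sect_disc}

This section answers three questions. It is not needed for the proofs.
\begin{enumerate}
\item Where does $\sqrt L$ come from, if there is no potential?
\item How sharp are the bounds?
\item How do we apply the local criterion?
\end{enumerate}

\subsection{Where does $\sqrt L$ come from?}

Let $G$ be the quenched expected number of visits to $0$ before $T^{\ex}_{B_L}$, starting from $0$. If $q=P_0^\omega[\sigma_1<T_{B_L}^{\ex}]$, then
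\[
\log G=\sum_{i\geq1}\frac{q^i}{i}=\sum_\gamma\frac{p^\omega(\gamma)}{i(\gamma)},
\]
where $\gamma$ runs over the non-trivial loops in $B_L$ rooted at $0$. Hence $(\bE[\log G])^2$ is the total mass of the pairs of such loops, taken in two independent environments.

Translate the second loop by $te_1$. The two loops intersect for $t=0$ and are disjoint for $t=2L+1$, so they touch for some $t$ in between. By~\eqref{indep}, a touching pair has the same averaged weight in two independent environments as in a single one.

Now fix a single uniformly elliptic environment and two roots. We show in Lemma~\ref{lem_two} that the total mass of touching pairs is bounded by a constant. The reason is that, when two loops touch, the walk can leak from either one into the other, so neither can belong to a much deeper trap that avoids the other root. Summing over $t$ gives
\[
(\bE[\log G])^2\leq C(2L+1).
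\]
The square appears because there are two traps and only one sliding parameter. Both theorems under $(UE)$ are refinements of this inequality.

\subsection{How sharp are the bounds?}

For Sinai's walk, $X_n/(\log n)^2$ is tight, so $\sup_y\PR[X_n=y]\geq c(\log n)^{-2}$. Moreover, the lower limit in Corollary~\ref{cor_lil} is finite for this walk~\cite{HS}. Our bounds are thus optimal for $d=1$, down to the iterated logarithm. For $d\geq2$ they are far from Conjecture~\ref{conj}, and we do not expect the value $2d$ in Theorem~\ref{thm_local} to be a true threshold.

Independence is used mainly through~\eqref{indep}. For comparison, there are stationary environments with long-range dependence in which the displacement is of order $(\log n)^2$ in any dimension~\cite{Dur}.

\subsection{How do we apply the local criterion?}

If $\bE[p^\omega(0,e)^{-s}]<\infty$ for some $s>0$ and all $e$, which is condition $(E)_0$ of~\cite{CR,FK}, then $\beta(\BB)=\infty$ and $\alpha\geq2d$.

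For an example in the other regime, let each site choose a uniform direction in $U$. Give probability $e^{-Y}$ to each of the other directions, where $Y\geq\log(2d)$ is independent of the direction and $\bP[Y>u]\sim u^{-a}$. For large $u$, a set whose outgoing probabilities are all below $e^{-u}$ must contain two sites with $Y\geq u$. Conversely, two such neighbors pointing at each other form a trap. It follows that $\beta(\BB)=2a$ and $\bar p_n\geq c(\log n)^{-2a}$. For $d\geq2$ and $a\leq d$, Theorem~\ref{thm_local} then gives
\[
\bar p_n=(\log n)^{-2a+o(1)}.
\]
No information on the recurrence or transience of this walk is needed.

\section{Proof of Theorem~\ref{thm_heat} and Theorem~\ref{thm_exit}}\label{sect_proof}

Both theorems rely on the following estimate, which is proved in Section~\ref{sect_dens}.

\begin{proposition}\label{prop_f}
Under $(UE)$, we have $f(S)\leq CS^{-2d}$ for all $S>0$.
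\end{proposition}

One may think of $f(S)$ as the number of traps of depth $S$ per site. The contact estimates imply that two such traps at distance much less than $S^2$ must intersect. The packing estimates imply that intersecting traps count as one.

\subsection{Contact estimates}\label{sect_contact}

Fix an elliptic $\omega$ and $\delta\in(0,1]$. Two paths $\gamma$ and $\gamma'$ are \emph{$\delta$-linked} if there exist $x\in\Ra(\gamma)$, $y\in\Ra(\gamma')$, a path from $x$ to $y$ and a path from $y$ to $x$, both of weight at least $\delta$. Under $(UE)$, touching paths are $\kappa$-linked.

For $u\neq v$, let $\mathcal L_{u,v}$ be the measure giving mass $p^\omega(\gamma)/i(\gamma)$ to each non-trivial loop $\gamma$ that is rooted at $u$ and avoids $v$. Its total mass can be arbitrarily large. The next lemma is deterministic.

\begin{lemma}\label{lem_two}
There is an absolute constant $C$ such that, for every elliptic $\omega$, all $u\neq v$ and all $\delta\in(0,1]$,
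\[
\mathcal L_{u,v}\otimes\mathcal L_{v,u}\bigl[\gamma\text{ and }\gamma'\text{ are $\delta$-linked}\bigr]\leq C\log^2(2/\delta).
\]
\end{lemma}

\begin{proof}
Define
\[
g(x)=1-P_x^\omega[T_u^+<T_v],\qquad g'(x)=1-P_x^\omega[T_v^+<T_u],
\]
and set $M=\max_{\Ra(\gamma)}g$ and $M'=\max_{\Ra(\gamma')}g'$. By ellipticity, $g(u)>0$. Also $M<1$, because from any site of $\gamma$ the walk can follow $\gamma$ back to $u$. Likewise $M'<1$.

\medskip
{\it The tail of $M$}
\medskip

We claim that
\begin{equation}\label{tailM}
\mathcal L_{u,v}[M\geq t]\leq\log(1/t)\qquad\text{for }0<t\leq1.
\end{equation}
The total mass of $\mathcal L_{u,v}$ is $\sum_{i\geq1}(1-g(u))^i/i=\log(1/g(u))$. This settles the case $t\leq g(u)$.

If $t>g(u)$, the set $H=\{g\geq t\}$ contains $v$ but not $u$. Let $q=P_u^\omega[T_u^+<T_H]$. With probability $1-q$, the walk from $u$ either never returns to $u$ or hits $H$ first. After hitting $H$, it fails to reach $u$ before $v$ with probability at least $t$. Hence $g(u)\geq t(1-q)$, and
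\[
\mathcal L_{u,v}[M\geq t]=\sum_{i\geq1}\frac{(1-g(u))^i-q^i}{i}=\log\frac{1-q}{g(u)}\leq\log\frac1t.
\]
By symmetry, \eqref{tailM} also holds for $M'$ under $\mathcal L_{v,u}$.

\medskip
{\it The effect of a link}
\medskip

Suppose that a path of weight at least $\delta$ leads from $x\in\Ra(\gamma)$ to $y\in\Ra(\gamma')$. Note that $y\neq u$. If the path visits $u$, we restart it from its last visit to $u$, which is also a site of $\gamma$. We may thus assume that it does not visit $u$ after time $0$.

Forcing the walk to follow this path gives $g(x)\geq\delta g(y)$. Moreover $g(y)\geq1-g'(y)$: this is clear if $y=v$, and otherwise the events $\{T_u^+<T_v\}$ and $\{T_v^+<T_u\}$ are disjoint under $P_y^\omega$. Consequently, $\delta$-linked loops satisfy
\begin{equation}\label{link}
M\geq\delta(1-M')\qquad\text{and}\qquad M'\geq\delta(1-M).
\end{equation}

\medskip
{\it Conclusion}
\medskip

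If $M$ and $M'$ are both below $1/2$, then both are at least $\delta/2$ by~\eqref{link}. By~\eqref{tailM}, these pairs have mass at most $\log^2(2/\delta)$.

If $2^{-k-1}<1-M'\leq2^{-k}$ for some $k\geq1$, then $M\geq\delta2^{-k-1}$. These pairs have total mass at most
\[
\sum_{k\geq1}\log\Bigl(\frac1{1-2^{-k}}\Bigr)\log\Bigl(\frac{2^{k+1}}\delta\Bigr)\leq C\log(2/\delta).
\]
The case $M\geq1/2$ is symmetric.
\end{proof}

We also need a version of Lemma~\ref{lem_two} which remembers that both roots lie in traps. Let $\Gamma_x^j$ be the set of loops rooted at $x$ with at least $2j$ excursions.

\begin{proposition}\label{prop_contact}
Assume $(E)$. Let $j\geq1$, $z\in\Z^d$, $\delta\in(0,1]$, and let $F\geq0$ be decreasing. Then
\begin{multline*}
\bE\Bigl[\sum_{\gamma,\gamma'}\frac{p^\omega(\gamma)}{\abs\gamma}\frac{p^\omega(\gamma')}{\abs{\gamma'}}F\bigl(\Ra(\gamma)-\Ra(\gamma')+z\bigr)\Bigr]\\
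\leq C\log^2(2/\delta)\,\ES^{\otimes2}\bigl[W_jW'_jF(R_j-R'_j)\bigr],
\end{multline*}
where the sum is over the pairs in $\Gamma_0^j\times\Gamma_z^j$ that are disjoint and $\delta$-linked.
\end{proposition}

\begin{proof}
We may assume $z\neq0$. Fix $\omega$. The \emph{head} $\hat\gamma$ of a loop $\gamma\in\Gamma_x^j$ consists of its first $j$ excursions, and its \emph{tail} $\check\gamma$ consists of the remaining ones. Let $\Phi(\gamma,\gamma')$ equal $F(\Ra(\gamma)-\Ra(\gamma')+z)$ if $\gamma$ and $\gamma'$ are disjoint, and $0$ otherwise. Then $\Phi(\gamma,\gamma')\leq\Phi(\hat\gamma,\hat\gamma')$.

Given a $\delta$-linked pair, mark one excursion of each loop so that the two marked excursions are $\delta$-linked. Then permute the excursions of each loop uniformly and independently. Consider the first loop, and let $i=i(\gamma)\geq 2j$. With probability at least $1/2$, the marked excursion ends up in the tail. Given this, the mean length of the head is at most $j\abs\gamma/(i-1)\leq2j\abs\gamma/i$. By Jensen's inequality, the average over permutations of
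\[
\frac1i\,\frac{j}{\abs{\hat\gamma}}\,\1{\text{the marked excursion is in the tail}}
\]
is at least $1/(4\abs\gamma)$. The same holds for $\gamma'$.

Permutations preserve weights, lengths and ranges. Hence the sum in the statement is at most
\[
16\sum_{\gamma\in\Gamma_0^j,\ \gamma'\in\Gamma_z^j}\frac{p^\omega(\gamma)}{i(\gamma)}\frac{p^\omega(\gamma')}{i(\gamma')}\,\frac j{\abs{\hat\gamma}}\frac j{\abs{\hat\gamma'}}\,\Phi(\gamma,\gamma')\,\1{\check\gamma,\check\gamma'\text{ are $\delta$-linked}}.
\]
We have $p^\omega(\gamma)=p^\omega(\hat\gamma)p^\omega(\check\gamma)$ and $i(\gamma)\geq i(\check\gamma)\geq1$. In a non-zero term, $\check\gamma$ avoids $z$ and $\check\gamma'$ avoids $0$. We can therefore sum over the tails with Lemma~\ref{lem_two}, which leaves
\[
C\log^2(2/\delta)\sum_{\hat\gamma,\hat\gamma'}p^\omega(\hat\gamma)p^\omega(\hat\gamma')\,\frac j{\abs{\hat\gamma}}\frac j{\abs{\hat\gamma'}}\,\Phi(\hat\gamma,\hat\gamma').
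\]
Only disjoint heads contribute. We take the expectation using~\eqref{indep}, translate $\hat\gamma'$ to the origin, and drop the disjointness constraint.
\end{proof}

\subsection{Packing estimates}\label{sect_pack}

In this section we again assume only $(E)$. Fix $S\geq1$. For a function of $\lambda$, let $\langle\cdot\rangle$ denote its average when $\log(1/\lambda)$ is uniform on $[2S,3S]$. We give a loop $\gamma$ the mass
\begin{equation}\label{def_mu}
\mu^\omega(\gamma)=\bigl\langle\lambda(1-\lambda)^{\abs\gamma}\bigr\rangle\,p^\omega(\gamma)\leq\frac{p^\omega(\gamma)}{S(\abs\gamma+1)}.
\end{equation}
The loops rooted at $x$, the trivial one included, have total mass $\bar w(x)=\langle w_\lambda(x)\rangle\leq1$. By Lemma~\ref{lem_w},
\begin{equation}\label{sandwich}
f(3S)\leq\bE[\bar w(0)]\leq f(S).
\end{equation}

Set $j=\lceil e^S\rceil$. For each $i$, the loops rooted at $x$ with $i$ excursions have total weight at most $1$. Since $\lambda\leq e^{-2S}$,
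\begin{equation}\label{few}
\bar w(x)-\mu^\omega(\Gamma_x^j)\leq2je^{-2S}\leq4e^{-S}.
\end{equation}
We also combine \eqref{def_mu}, Proposition~\ref{prop_contact} with $F=1$, and Lemma~\ref{lem_w}. This gives, for all $z$ and $\delta$,
\begin{equation}\label{contact_mu}
\bE\Bigl[\sum_{\substack{\gamma\in\Gamma_0^j,\ \gamma'\in\Gamma_z^j\\ \text{disjoint, $\delta$-linked}}}\mu^\omega(\gamma)\mu^\omega(\gamma')\Bigr]\leq C\,\frac{\log^2(2/\delta)}{S^2}\,f(S)^2.
\end{equation}

Let $\Gamma_0$ be a deterministic set of loops rooted at $0$, and let $\Gamma_x$ be its translate by $x$. For an integer $r\geq1$, we define
\[
N=\sum_{x\in B_r}\mu^\omega(\Gamma_x),\qquad\bar N=\sum_{x\in B_r}\bar w(x),
\]
and
\[
K=\sup_{z\in\Z^d}\bE\Bigl[\sum_{\substack{\gamma\in\Gamma_0,\ \gamma'\in\Gamma_z\\ \text{touching}}}\mu^\omega(\gamma)\mu^\omega(\gamma')\Bigr].
\]
Expanding the square, we write $N^2=N_{\rm dis}+N_{\rm int}$, according to whether the two loops are disjoint or intersect.

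\begin{proposition}\label{prop_pack}
We have
\begin{equation}\label{dis}
\bE[N_{\rm dis}]\leq2dr\abs{B_r}^2K.
\end{equation}
Moreover, there is an absolute constant $C$ such that, for every elliptic $\omega$ and every $\epsilon\in(0,1]$,
\begin{equation}\label{int}
N_{\rm int}\leq C\bigl(\epsilon\bar N^2+\log(2/\epsilon)\bar N\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We treat the two kinds of pairs in turn.

\medskip
{\it Disjoint loops}
\medskip

Let $\nu(\gamma)=\bE[\mu^\omega(\gamma)]$. For $\gamma,\gamma'\in\Gamma_0$, let $\Sigma=\Ra(\gamma)-\Ra(\gamma')$. The loops $\gamma$ and $\gamma'+z$ are disjoint exactly when $z\notin\Sigma$, and they touch exactly when $z\in\partial\Sigma$. By~\eqref{indep},
\[
\bE[N_{\rm dis}]=\sum_{x,y\in B_r}\nu\otimes\nu[y-x\notin\Sigma],\qquad K=\sup_z\ \nu\otimes\nu[z\in\partial\Sigma].
\]
Fix a lattice path from $0$ to $y-x$ with at most $2dr$ steps. We always have $0\in\Sigma$. So if $y-x\notin\Sigma$, then this path contains a point of $\partial\Sigma$. A union bound proves~\eqref{dis}.

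\medskip
{\it Intersecting loops}
\medskip

Here we may include all loops. Fix $x,y\in B_r$ and $\lambda'\leq\lambda$. Run two independent walks in $\omega$, from $x$ until time $\zeta_\lambda$ and from $y$ until an independent time $\zeta_{\lambda'}$. Let $I(x,y)$ be the probability that both end at their starting points and that their ranges intersect. Put $h_y(z)=P_z^\omega[T_y\leq\zeta_{\lambda'}]\in(0,1]$.

Since $\lambda'\leq\lambda$, the strong Markov property shows that the first walk visits $\{h_y\geq t\}$ with probability at most $h_y(x)/t$. By~\eqref{hit}, it does so and ends at $x$ with probability at most
\[
w_\lambda(x)\min\{1,h_y(x)/t\}.
\]
Again by~\eqref{hit}, the second walk visits $\{h_y\leq t\}$ and ends at $y$ with probability at most $t\,w_{\lambda'}(y)$.

A common point $z$ of the two ranges satisfies $2^{-k-1}<h_y(z)\leq2^{-k}$ for some $k\geq0$. Therefore, with $h=h_y(x)$,
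\begin{align*}
I(x,y)&\leq w_\lambda(x)w_{\lambda'}(y)\sum_{k\geq0}\min\{2^{-k},2h\}\\
&\leq Cw_\lambda(x)w_{\lambda'}(y)\,h\log(2/h)\\
&\leq Cw_\lambda(x)w_{\lambda'}(y)\bigl(\epsilon+h\log(2/\epsilon)\bigr).
\end{align*}
The last line uses $h\log(\epsilon/h)\leq\epsilon$.

By~\eqref{hit}, we have $\sum_yh_y(x)w_{\lambda'}(y)=1$. Writing $N_\lambda=\sum_{x\in B_r}w_\lambda(x)$, we obtain
\[
\sum_{x,y\in B_r}I(x,y)\leq C\bigl(\epsilon N_\lambda N_{\lambda'}+\log(2/\epsilon)(N_\lambda+N_{\lambda'})\bigr).
\]
This bound is symmetric in $\lambda$ and $\lambda'$, so it also holds for $\lambda'>\lambda$. Averaging over $\lambda$ and $\lambda'$ independently gives~\eqref{int}.
\end{proof}

\subsection{The density of traps: proof of Proposition~\ref{prop_f}}\label{sect_dens}

\begin{proof}[Proof of Proposition~\ref{prop_f}]
We apply Proposition~\ref{prop_pack} with $\Gamma_0=\Gamma_0^j$ and $r=\lfloor bS^2\rfloor$. Here $b\in(0,1)$ is a small constant, and $S$ is large in terms of $b$. Touching loops are $\kappa$-linked, so~\eqref{contact_mu} gives $K\leq CS^{-2}f(S)^2$.

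By~\eqref{few}, we have $\bar N\leq N+1$ for large $S$. Taking for $\epsilon$ a small absolute constant in~\eqref{int}, we get $N_{\rm int}\leq N^2/2+C$. Hence $N^2\leq2N_{\rm dis}+C$, and by~\eqref{dis},
\[
\bE[N]^2\leq\bE[N^2]\leq Cb\abs{B_r}^2f(S)^2+C,
\]
where $C$ does not depend on $b$. By~\eqref{sandwich},
\[
f(3S)\leq\frac{\bE[N]+1}{\abs{B_r}}\leq C\sqrt b\,f(S)+\frac C{\abs{B_r}}.
\]
We fix $b$ so that $C\sqrt b\leq3^{-2d-1}$. The function $\phi(S)=S^{2d}f(S)$ then satisfies $\phi(3S)\leq\phi(S)/3+C$ for all $S\geq S_0(d,\kappa)$. Since $\phi\leq(3S_0)^{2d}$ on $[0,3S_0]$, it is bounded.
\end{proof}

\subsection{Fixed times: proof of Theorem~\ref{thm_heat}}

\begin{proof}[Proof of Theorem~\ref{thm_heat}]
The first inequality follows from translation invariance. For the second, let $\Pi$ be the transition matrix in $\omega$. We have $\Pi^2(x,x)\geq\kappa^2$, so that
\[
\Pi^2=\kappa^2\,\mathrm{Id}+(1-\kappa^2)\widetilde\Pi
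\]
for a stochastic matrix $\widetilde\Pi$. Thus $\Pi^{2n}=\sum_kb_n(k)\widetilde\Pi^k$, where $b_n$ is the binomial law with parameters $n$ and $1-\kappa^2\geq3/4$.

Let $l=\lceil\sqrt n\rceil$, and split the non-negative integers into intervals $I$ of length $l$. Since $b_n$ is unimodal and bounded by $C/l$, we have $\sum_I\max_Ib_n\leq C/l$. By the strong Markov property, $\sum_{k\in I}\widetilde\Pi^k(x,0)\leq\sum_{k<l}\widetilde\Pi^k(0,0)$ for each $I$. Hence
\[
\sup_x\Pi^{2n}(x,0)\leq\frac Cl\sum_{k<l}\widetilde\Pi^k(0,0).
\]

For $k<l$, the sum $\sum_{m\leq4l}b_m(k)$ is at least the probability of having $l$ or more successes in $4l$ trials. By Markov's inequality, this probability is at least $2/3$. Therefore
\[
\sup_x\Pi^{2n}(x,0)\leq\frac Cl\sum_{m\leq4l}\Pi^{2m}(0,0)\leq Cw_{1/(9l)}(0).
\]
By Proposition~\ref{prop_f}, the expectation of the right-hand side is at most $C(\log 9l)^{-2d}$. Odd times are covered because $\sup_x\Pi^n(x,0)$ is non-increasing in $n$.
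\end{proof}

\subsection{Gaussian tails: proof of Theorem~\ref{thm_exit}}

We first show that a trap has to widen as it gets deeper.

\begin{lemma}\label{lem_width}
Assume $(UE)$. There exists $c_1>0$ such that, for all $J\geq j\geq1$, $L\geq1$ and $\theta\in(0,1]$,
\[
\ES[W_J;R_J\subset B_L]\leq2\exp\bigl(\theta L-c_1\sqrt\theta\log(J/j)\bigr)\,\ES[W_j].
\]
\end{lemma}

\begin{proof}
For a finite set $\Sigma$ containing $0$, let $t(\Sigma)=\max\{t\geq0:te_1\in\Sigma\}$. Define
\[
\Psi(i,i')=\ES^{\otimes2}\bigl[W_iW'_{i'}e^{-\theta t(R_i-R'_{i'})}\bigr],\qquad\Psi(i)=\Psi(i,i).
\]
By Lemma~\ref{lem_shuffle}(1), $\Psi$ is non-increasing in each argument.

If $t(R_i-R'_{i'})=t$, then the first loop touches the translate of the second by $z=(t+1)e_1$. Recall that $W_i/i=1/\sigma_i$. We use~\eqref{indep}, and then Proposition~\ref{prop_contact} with this $z$, with $\delta=\kappa$ and with $F(\Sigma)=\1{t(\Sigma)\leq t}$. For every $k\geq1$, this yields
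\[
\sum_{i,i'\geq2k}\frac{\ES^{\otimes2}[W_iW'_{i'};\,t(R_i-R'_{i'})=t]}{ii'}\leq C\,\ES^{\otimes2}[W_kW'_k;\,t(R_k-R'_k)\leq t].
\]
Multiplying by $e^{-\theta t}$ and summing over $t\geq0$, we get
\[
\sum_{i,i'\geq2k}\frac{\Psi(i,i')}{ii'}\leq\frac C\theta\,\Psi(k).
\]

For any integer $m\geq1$, the left-hand side is at least $(m\log2)^2\Psi(2^{m+1}k)$. Choosing $m=\lceil C'/\sqrt\theta\rceil$ with $C'$ large, we obtain $\Psi(2^{m+1}k)\leq\Psi(k)/2$ for all $k$. By iteration,
\[
\Psi(J)\leq2\exp\bigl(-2c_1\sqrt\theta\log(J/j)\bigr)\Psi(j).
\]
It remains to note that $\Psi(j)\leq\ES[W_j]^2$ and $\Psi(J)\geq e^{-2\theta L}\,\ES[W_J;R_J\subset B_L]^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_exit}]
By enlarging $C$, we may assume that $n$ is large and that $L\leq(\log n)^2$. We may also take $L$ to be an integer. Let $c_0=1/(8\log(1/\kappa))$.

\medskip
{\it First case: $L\leq c_0\log n$}
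\medskip

From any site, the walk leaves $B_L$ within $3L$ steps with probability at least $\kappa^{3L}\geq n^{-3/8}$. Hence
\[
P_x^\omega[T^{\ex}_{B_L}>n]\leq(1-n^{-3/8})^{\lfloor n/(3L)\rfloor}\leq e^{-(\log n)^2}.
\]

\medskip
{\it Second case: $L>c_0\log n$}
\medskip

Let $\zeta=\zeta_{1/n}$, which is at most $n$ with probability at least $1/2$. We decompose according to $y=X_\zeta$ and apply the strong Markov property at $T_y$. This gives
\[
\max_xP_x^\omega[T_{B_L}^{\ex}>n]\leq2\max_xP_x^\omega[\zeta<T_{B_L}^{\ex}]\leq2\sum_{y\in B_L}P_y^\omega[X_\zeta=y,\ \zeta<T^{\ex}_{B_L}].
\]
Let $J=\lceil n^{1/2}\rceil$. By translation invariance and Lemma~\ref{lem_shuffle}(2), the expectation of the right-hand side is at most
\begin{equation}\label{two_terms}
2\abs{B_L}\frac Jn+8\abs{B_L}\,\ES[W_J;R_J\subset B_{2L}].
\end{equation}
The first term is at most $n^{-1/3}\leq\exp(-c_0(\log n)^2/(3L))$.

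For the second term, let $j=\lceil n^{1/4}\rceil$ and $h=\log(J/j)$, so that $\frac15\log n\leq h\leq\log n$. We apply Lemma~\ref{lem_width} with $\sqrt\theta=c_2h/L$, where $c_2=\min\{c_0,c_1/4\}$. Then $\theta\leq1$, and
\[
\ES[W_J;R_J\subset B_{2L}]\leq2\exp\Bigl(-\frac{c_1c_2h^2}{2L}\Bigr)\ES[W_j].
\]
By Lemma~\ref{lem_w} and Proposition~\ref{prop_f}, we have $\abs{B_L}\,\ES[W_j]\leq CL^d(\log n)^{-2d}\leq C$. Inserting these bounds in~\eqref{two_terms} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_lil}]
Take $L=2^k$ and $n=\lceil\exp(A\sqrt{L\log k})\rceil$. By Theorem~\ref{thm_exit},
\[
\bP\Bigl[\max_xP_x^\omega[T^{\ex}_{B_L}>n]>1/2\Bigr]\leq Ck^{-cA^2},
\]
which is summable for large $A$. Outside this event, $\max_xE_x^\omega[T_{B_L}^{\ex}]\leq2n$. The first claim follows from the Borel--Cantelli lemma and monotonicity in $L$.

Next, take $n_k=\lceil\exp(2^k)\rceil$ and $L_k=\epsilon4^k/\log k$. Then $\PR[T^{\ex}_{B_{L_k}}>n_k]\leq Ck^{-c/\epsilon}$, which is summable for small $\epsilon$. So, almost surely, $\max_{m\leq n}\|X_m\|_\infty\geq L_k$ for all large $k$ and all $n\in[n_k,n_{k+1}]$. This gives the second claim.
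\end{proof}

\section{Local trapping regime}\label{sect_local}

We now turn to Theorem~\ref{thm_local}, so that $d\geq2$ and only $(E)$ is assumed. Small loops will be controlled by the box $\BB$. Large loops that touch will be linked by a detour around the sites where ellipticity is poor.

For a finite non-empty set $A$, let
\[
Q_A=\max\{p^\omega(x,e):x\in A,\ e\in U,\ x+e\notin A\}.
\]

\begin{lemma}\label{lem_box}
There exist a box $\BB\supset B_1$ and a constant $C$, depending only on $d$, such that for every finite $B\subset\Z^d$ and every $t>0$,
\[
\bP[Q_A\leq t\text{ for some non-empty }A\subset B]\leq C\abs B^C\max_{x\in\BB}\PR_x\Bigl[T_\BB^{\ex}>\frac1{4dt}\Bigr].
\]
\end{lemma}

\begin{proof}
For a non-empty $\tau\subset U$, let $n_A(\tau)$ be the number of $x\in A$ such that $\{e:x+e\notin A\}=\tau$. We say that a site $x$ \emph{blocks} $\tau$ if $p^\omega(x,e)\leq t$ for all $e\in\tau$, and we let $q_\tau$ be the probability of this event. Then
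\[
\bP[Q_A\leq t]=\prod_\tau q_\tau^{\,n_A(\tau)}.
\]

By Dickson's lemma, any set of vectors of a fixed length with non-negative integer entries has finitely many minimal elements for the coordinatewise order. So there are finite non-empty sets $A_1,\ldots,A_m$, depending only on $d$, such that every $n_A$ dominates one of the $n_{A_i}$. Let $\BB$ be a box containing $B_1$ and all the $A_i$.

Suppose that $Q_A\leq t$ for some $A\subset B$. Then, for some $i$, we can find distinct sites of $B$ of which $n_{A_i}(\tau)$ block $\tau$, for each $\tau$. A union bound over these sites shows that the probability in the statement is at most
\[
\sum_{i=1}^m\abs B^{\abs{A_i}}\,\bP[Q_{A_i}\leq t].
\]
Finally, if $Q_{A_i}\leq t$, each step from $A_i$ leaves $A_i$ with probability at most $2dt$. Hence $P_x^\omega[T_\BB^{\ex}>1/(4dt)]\geq1/2$ for $x\in A_i$.
\end{proof}

Two sites are \emph{$*$-adjacent} if their $\ell^\infty$-distance is $1$. We use the following classical fact (see~\cite[Lemma 2.23]{Kes} and~\cite{Tim}). Let $d\geq2$ and let $\mathcal C$ be a finite $*$-connected set. Then the set $\partial^*\mathcal C$ of sites that are $*$-adjacent to $\mathcal C$, and that lie in the infinite nearest-neighbor component of $\Z^d\setminus\mathcal C$, is nearest-neighbor connected.

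A site $x$ is \emph{bad} if $\min_ep^\omega(x,e)<\eta$, and a \emph{bad cluster} is a $*$-connected component of the set of bad sites. By $(E)$, bad sites are as rare as we wish when $\eta$ is small. We fix $\eta\in(0,1)$ such that, for every $k\geq1$, the origin belongs to a bad cluster of more than $k$ sites with probability at most $e^{-k}$.

\begin{lemma}\label{lem_detour}
Let $\gamma$ and $\gamma'$ be paths whose ranges have $\ell^\infty$-diameter larger than $k\geq 1$. Suppose that $x\in\Ra(\gamma)$ and $y\in\Ra(\gamma')$ are neighbors, and that neither belongs to a bad cluster of more than $k$ sites. Then $\gamma$ and $\gamma'$ are $\delta$-linked with $\delta=\eta^{3^dk}$.
\end{lemma}

\begin{proof}
This is clear if neither $x$ nor $y$ is bad. Otherwise, let $\mathcal C$ be the bad cluster that meets $\{x,y\}$. The set $\partial^*\mathcal C$ is connected, has at most $3^dk$ sites, and contains no bad site. It is therefore enough to show that both paths meet it.

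If $x$ lies in the infinite component of $\Z^d\setminus\mathcal C$, then $x\in\partial^*\mathcal C$. Suppose that it does not. The range of $\gamma$ is too large to fit in the smallest rectangular box containing $\mathcal C$, so it meets that infinite component. Being connected and containing $x$, it contains a site of that component which is a neighbor of $\mathcal C$. This site is in $\partial^*\mathcal C$. The same argument applies to $\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_local}]
Let $\BB$ be given by Lemma~\ref{lem_box}, and write $\beta=\beta(\BB)$.

\medskip
{\it Upper bound on $\alpha$}
\medskip

Summing~\eqref{offdiag} over $y\in\BB$ gives $\PR_x[T_\BB^{\ex}\geq n]\leq\abs\BB\,\bar p_n$. Hence $\log T_\BB^{\ex}$ has finite annealed moments of every order below $\alpha$. This means that $\alpha\leq\beta$.

For the lower bound, we may assume $\beta>0$. We fix $0<s<s'<\min\{\beta,2d\}$ and use the notations of Section~\ref{sect_pack}, with $S$ large. We set
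\[
V=\lceil S^{3d}\rceil,\qquad k=\lceil(3d^2+10d+1)\log S\rceil.
\]
Let $\Gamma_0$ be the set of loops in $\Gamma_0^j$ which leave $B_k$ and visit at most $V$ sites.

\medskip
{\it The discarded loops}
\medskip

The loops outside $\Gamma_0^j$ are controlled by~\eqref{few}. For those with a large range, the strong Markov property and translation invariance give, for any $\lambda$,
\begin{align*}
\ES\bigl[\abs{\{X_0,\ldots,X_{\zeta_\lambda}\}};X_{\zeta_\lambda}=0\bigr]
&=\sum_y\PR[T_y\leq\zeta_\lambda,\ X_{\zeta_\lambda}=0]\\
&\leq\sum_y\PR_y[X_{\zeta_\lambda}=0]=1.
\end{align*}
So the loops rooted at $0$ that visit more than $V$ sites have expected mass at most $1/V$.

The loops rooted at $0$ that stay in $B_k$ have mass at most $\langle P_0^\omega[\zeta_\lambda<T^{\ex}_{B_k}]\rangle$. Let $t=\exp(-S/\abs{B_k})$, and suppose that $Q_A>t$ for every non-empty $A\subset B_k$. Then each site of $B_k$ is joined to the outside of $B_k$ by a self-avoiding path whose steps all have probability above $t$. Indeed, the sites for which this fails would form a set $A$ with $Q_A\leq t$. It follows that $E_0^\omega[T_{B_k}^{\ex}]\leq\abs{B_k}e^S$, and so, for $\lambda\leq e^{-2S}$,
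\[
P_0^\omega[\zeta_\lambda<T_{B_k}^{\ex}]\leq\lambda E_0^\omega[T^{\ex}_{B_k}]\leq\abs{B_k}e^{-S}.
\]
By Lemma~\ref{lem_box} and $s'<\beta$, the remaining environments have probability at most $C(\log S)^CS^{-s'}$. Altogether,
\begin{equation}\label{discard}
\bE[\bar w(0)-\mu^\omega(\Gamma_0)]\leq CS^{-s}.
\end{equation}

\medskip
{\it Contacts between the remaining loops}
\medskip

By the choice of $k$, with probability at least $1-S^{-10d}$, no site of $B_{V+1}$ belongs to a bad cluster of more than $k$ sites. A loop of $\Gamma_0$ stays in $B_V$. So, on this event, Lemma~\ref{lem_detour} shows that every touching pair in $\Gamma_0\times\Gamma_z$ is $\delta$-linked, with $\log(2/\delta)\leq C\log S$. On the complementary event, we use that the total mass of pairs is at most $1$. By~\eqref{contact_mu},
\begin{equation}\label{K_ell}
K\leq C\,\frac{(\log S)^2}{S^2}f(S)^2+S^{-10d}.
\end{equation}

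\medskip
{\it Conclusion}
\medskip

We apply Proposition~\ref{prop_pack} with $r=\lfloor bS^2/(\log S)^2\rfloor$ and $\epsilon=1/\abs{B_r}$, where $b\in(0,1)$ is a small constant. Since $\bar N\leq\abs{B_r}$, the bound~\eqref{int} becomes $N_{\rm int}\leq C\bar N\log S$. Using \eqref{sandwich}, \eqref{dis} and \eqref{K_ell}, we get
\[
\bE[\mu^\omega(\Gamma_0)]^2\leq\frac{\bE[N^2]}{\abs{B_r}^2}\leq Cbf(S)^2+CS^{2-10d}+C\,\frac{\log S}{\abs{B_r}}f(S),
\]
where $C$ does not depend on $b$. We take square roots and apply $\sqrt{xy}\leq bx+y/b$ to the last term. Together with \eqref{sandwich} and \eqref{discard}, this gives
\[
f(3S)\leq C\sqrt b\,f(S)+\frac{C\log S}{b\abs{B_r}}+CS^{-s}.
\]

We fix $b$ so that $C\sqrt b\leq3^{-2d-1}$. Since $s<2d$, we obtain, for all large $S$,
\[
f(3S)\leq3^{-2d-1}f(S)+CS^{-s}.
\]
As in Section~\ref{sect_dens}, this implies that $S^sf(S)$ is bounded. Finally, $(1-1/n)^m\geq1/e$ for $m<n$, so that
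\[
\bar p_n\leq e\,f(\log n)\leq C(\log n)^{-s}.
\]
Thus $\alpha\geq s$. Letting $s$ increase to $\min\{\beta,2d\}$ completes the proof.
\end{proof}

\end{document}
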